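# Automatic strict outerness and the classification of actions with faithful Connes–Takesaki module

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an action of a second countable locally compact group on a factor with separable predual is strictly outer whenever no nontrivial group element acts approximately innerly. This extends Izumi's automatic minimality theorem and answers a question of Marrakchi and Vaes in the remaining case, that of type III factors. We also prove that actions on an injective type III factor with a given faithful Connes–Takesaki module are unique up to cocycle conjugacy if and only if the group is amenable.

## 1. Introduction

Von Neumann algebras have separable preduals, $G$ is a second countable locally compact group, and actions are continuous. An action $\alpha$ on a factor $M$ is *strictly outer* if $M'\cap(M\rtimes_\alpha G)=\mathbb C$. For compact groups this is equivalent to minimality [V].

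Let $(\widetilde M,\theta,\tau)$ be the core of $M$, and let $F^M=(Z(\widetilde M),\theta)$ be the flow of weights. The Connes–Takesaki module $\operatorname{mod}\sigma\in\operatorname{Aut}(F^M)$ of an automorphism $\sigma$ is the restriction of its canonical extension $\widetilde\sigma$ to $Z(\widetilde M)$. Approximately inner automorphisms have trivial module.

Izumi [I, Theorem 5.9 and Corollary 5.10] proved the following for an action of a **compact** group on a type III factor $M$ with faithful module:

1. the action is minimal;
2. if $M$ is injective, the module determines the action up to conjugacy.

### Previous results

Marrakchi and Vaes [MV] proved that outer actions on full factors are strictly outer. They asked [MV, Question 9] whether an action on an arbitrary factor is strictly outer as soon as $G\to\operatorname{Aut}(M)/\overline{\operatorname{Inn}}(M)$ is injective.

Morando [Mo] proved this for semifinite factors and left type III open. For general factors he obtained strict outerness when every nontrivial group element acts with spectral gap. No automorphism of an injective factor has spectral gap in his sense, so that result does not contain (1).

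Uniqueness as in (2), up to cocycle conjugacy, is known for discrete amenable groups (Sutherland–Takesaki [ST2]) and for $\mathbb R$ (Shimada [Sh]). Related results are the following.

- Yamanouchi [Y] extended Izumi's construction of dual actions from cocycles to locally compact groups.
- Masuda and Tomatsu [MT1] classified further classes of minimal actions of compact groups.
- Nishihara [N] treats amenable groups with a compact open subgroup.
- Houdayer and Marrakchi [HM] classified flows with full Connes spectrum on the hyperfinite II$_1$ factor. They identify connected noncompact groups as the main difficulty in going further.

### New results

**Theorem A.** *Let $\alpha$ be an action of $G$ on a factor $M$. If $\alpha_g\notin\overline{\operatorname{Inn}}(M)$ for every $g\ne e$, then $\alpha$ is strictly outer. In particular, every action with faithful module is strictly outer.*

This answers the question of Marrakchi and Vaes for all factors with separable predual. It removes compactness from (1) and also weakens the hypothesis on the action.

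**Theorem B.** *Let $M$ be an injective type III factor and $m:G\to\operatorname{Aut}(F^M)$ a continuous injective homomorphism. Call an action $\alpha$ on $M$ with $\operatorname{mod}\alpha=m$ a lift of $m$. Lifts exist, and the following are equivalent.*

1. *$G$ is amenable.*
2. *For any lifts $\alpha,\beta$, there are $\sigma\in\overline{\operatorname{Inn}}(M)$ and a $\beta$-cocycle $v$ such that $\sigma\alpha_g\sigma^{-1}=\operatorname{Ad}v_g\circ\beta_g$ for all $g$.*
3. *Any two lifts are cocycle conjugate.*

Liftings of the module go back to [ST3]; the equivalence is the new assertion. Every $G$ occurs in Theorem B. Indeed, take the Gaussian action associated with the regular representation of $G\times\mathbb R$. Then $G$ acts faithfully, and the ergodic action of $\mathbb R$ is the flow of weights of a Krieger factor.

## 2. Preliminaries

Put $\Gamma=G\times\mathbb R$ and identify $G$ with $G\times\{0\}$. An action $\alpha$ on $M$ gives an action $(g,s)\mapsto\widetilde\alpha_g\theta_s$ of $\Gamma$ on $\widetilde M$, which scales $\tau$ by $e^{-s}$. The canonical extension is continuous in the $u$-topology (see [MT2]).

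Write $(R,\operatorname{Tr})$ for the injective II$_\infty$ factor. We use the following known results.

**(F1)** [CT, Theorems II.5.1 and III.5.1; Ta, Chapter XII]. Let a flow $\theta$ on a semifinite algebra $N$ scale a faithful normal semifinite trace $\tau$ by $e^{-s}$. Then $N'\cap(N\rtimes_\theta\mathbb R)=Z(N)$, every unitary $\theta$-cocycle is a coboundary, and $(N,\theta,\tau)$ is the core of $N^\theta$. An automorphism preserving $\tau$ and commuting with $\theta$ is the canonical extension of its restriction to $N^\theta$.

**(F2)** [C2, H1, KST]. The injective factors of types II$_\infty$ and III$_1$ are unique. An automorphism of an injective type III factor with trivial module is approximately inner.

Combined with (F1), this shows that all flows $\kappa$ on $R$ with $\operatorname{Tr}\circ\kappa_s=e^{-s}\operatorname{Tr}$ are conjugate. It also shows that a trace-preserving automorphism commuting with such a flow is a limit of automorphisms $\operatorname{Ad}w_n$ with $w_n\in\mathcal U(R^\kappa)$.

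**(F3)** [H2, Theorem 2.3]. For every $k$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Let $\xi_i,\eta_i$, $i\le k$, be unit vectors in a normal Hilbert $M$-bimodule. Suppose a family $(c_j)$ in $M$ satisfies
$$\sum_jc_j^*c_j=\sum_jc_jc_j^*=1,\qquad \sum_j\|c_j\xi_i-\eta_ic_j\|^2<\delta\quad(i\le k).$$
Then some unitary $w\in M$ satisfies $\|w\xi_i-\eta_iw\|<\varepsilon$ for all $i$.

**(F4)** [TT; NT, Chapter VII]. A von Neumann subalgebra of $L^\infty(\Gamma)$ invariant under left and right translations equals $L^\infty(\Gamma/\Sigma)$ for a closed normal subgroup $\Sigma$. In the regular representation of any crossed product,
$$(N\rtimes\Gamma)\cap(1\otimes L^\infty(\Gamma/\Sigma))'=N\rtimes\Sigma .$$

**Lemma 1.** *Let $H\subset\Gamma$ be a closed subgroup with $H\cap G=\{e\}$. Then either $H$ is countable, discrete and abelian, or the projection $H\to\mathbb R$ is a topological isomorphism. If $H$ is normal, it is central.*

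*Proof.* The group $H$ injects continuously into $\mathbb R$, so it is abelian and has no nontrivial compact subgroup. By the structure theorem for locally compact abelian groups, it has an open subgroup $\mathbb R^n$, and necessarily $n\le1$. If $n=0$, then $H$ is discrete. If $n=1$, this subgroup already maps onto $\mathbb R$, so it equals $H$. If $H$ is normal, then $[\Gamma,H]\subset H\cap G=\{e\}$. ∎

Let $\mathcal H=L^2(M)$ be the standard bimodule. We write $\vartheta(\xi)$ for the canonical action of an automorphism $\vartheta$ on $\mathcal H$, and $u_g$ for the canonical implementation of $\alpha_g$. For a faithful normal state $\varphi$, put $\varphi_g=\varphi\circ\alpha_g$. Relative modular operators satisfy
$$\Delta_{\psi,\varphi}^{1/2}\,x\varphi^{1/2}=\psi^{1/2}x,\qquad u_k^*\Delta_{\varphi_g,\varphi_h}u_k=\Delta_{\varphi_{gk},\varphi_{hk}},$$
$$\Delta^{it}_{\psi',\varphi'}\xi=[D\psi':D\psi]_t\,(\Delta^{it}_{\psi,\varphi}\xi)\,[D\varphi':D\varphi]_t^*. \tag{2.1}$$

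**Lemma 2.** *There is a faithful normal state $\varphi$ such that $(g,h)\mapsto\Delta^{it}_{\varphi_g,\varphi_h}$ is continuous in operator norm for every $t$.*

*Proof.* Take $0\ne f\in C_c(G)^+$ and a compact neighbourhood $O$ of $e$. Put $C=(\operatorname{supp}f)O$. For $h\in O$ we have
$$|f(kh^{-1})-f(k)|\le\epsilon(h)1_C(k),$$
where $\epsilon(h)\to0$ as $h\to e$.

By compactness, there are a finitely supported probability measure $\mu$ and a constant $c$ with $1_C\le c\,\mu*f$. The function $w=\sum_{n\ge0}2^{-n}\mu^{*n}*f$ is integrable for left Haar measure and satisfies
$$|w(kh^{-1})-w(k)|\le2c\,\epsilon(h)\,w(k).$$

Let $\omega$ be a faithful normal state, and let $\varphi$ be the normalization of $\int w(k)\,\omega\circ\alpha_k\,dk$. Change variables and use continuity of the modular function of $G$. For $h$ near $e$ we obtain
$$e^{-\eta}\varphi\le\varphi_h\le e^{\eta}\varphi,\qquad \eta=\eta(h)\to0\text{ as }h\to e.$$
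Hence $e^{-\eta}\Delta_\varphi\le\Delta_{\varphi_h,\varphi}\le e^\eta\Delta_\varphi$ as closed forms.

The bounded functions $\ell_n(r)=\log\frac{r+1/n}{1+r/n}$ are operator monotone on $[0,\infty)$ and satisfy $\ell_n(e^\eta r)\le\ell_n(r)+\eta$. Thus $\|\ell_n(\Delta_{\varphi_h,\varphi})-\ell_n(\Delta_\varphi)\|\le\eta$. Exponentiating and letting $n\to\infty$ gives
$$\|[D\varphi_h:D\varphi]_t-1\|\le\eta(h)|t|.$$
Since $[D\varphi_{hk}:D\varphi_k]_t=\alpha_k^{-1}([D\varphi_h:D\varphi]_t)$, the lemma follows from (2.1). ∎

## 3. A criterion for approximate innerness

**Lemma 3.** *Let $M$ be properly infinite, $\vartheta\in\operatorname{Aut}(M)$, $\varphi$ a faithful normal state, and $\psi=\varphi\circ\vartheta^{-1}$. Let $A_n,B_n:\mathcal H\to L_n\otimes\mathcal H$ be isometries, where the $L_n$ are separable Hilbert spaces. Assume that $A_n$ is right $M$-linear, that $B_n$ is left $M$-linear, and that*

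*(a) $\|A_n\xi-B_n\vartheta(\xi)\|\to0$ for every $\xi\in\mathcal H$;*

*(b) $\|(1\otimes\Delta_{\psi,\varphi}^{it}-1)A_n\varphi^{1/2}\|\to0$ for every $t\in\mathbb R$.*

*Then $\vartheta$ is approximately inner.*

*Proof.* We suppress $n$, and write $\approx$ when the norm of a difference tends to $0$. In an orthonormal basis of $L_n$,
$$A\xi=(a_j\xi)_j=:a\xi,\qquad B\xi=(\xi b_j)_j=:\xi b,$$
where $a_j,b_j\in M$ and $\sum a_j^*a_j=1=\sum b_jb_j^*$. We turn these two families into a single family as in (F3).

*Step 1: smoothing.* Put $\Delta=\Delta_{\psi,\varphi}$ and
$$a_j'=\pi^{-1/2}\int e^{-t^2}[D\psi:D\varphi]_t\,\sigma_t^\varphi(a_j)\,dt .$$
The column $a'$ is an average of isometric columns, so $\sum a_j'^*a_j'\le1$. With $k(r)=e^{-r^2/4}$ we have
$$a'\varphi^{1/2}=k(\log\Delta)\,a\varphi^{1/2},\qquad \psi^{1/2}a'=\Delta^{1/2}k(\log\Delta)\,a\varphi^{1/2}.$$

By (b) and Lévy's continuity theorem, the spectral measures of $\log\Delta$ at $a\varphi^{1/2}$ converge weakly to the point mass at $0$. The functions $k(r)$ and $e^{r/2}k(r)$ are bounded, continuous and equal to $1$ at $0$. Therefore
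$$a'\varphi^{1/2}\approx a\varphi^{1/2}\approx\psi^{1/2}a'.$$
Density of $\varphi^{1/2}M$ gives $a'\xi\approx a\xi$ for every $\xi$. By (a),
$$a'\xi\approx\vartheta(\xi)b\quad(\xi\in\mathcal H),\qquad \psi^{1/2}a'\approx\psi^{1/2}b. \tag{3.1}$$

*Step 2: bounding the row norm.* Let $d=\sum_j(a_j'-b_j)(a_j'-b_j)^*$, an element of the extended positive part of $M$. By (3.1), there are $0<\epsilon=\epsilon_n\to0$ with $\psi(d)\le\epsilon^4$.

Put $q=1_{[0,\epsilon^2]}(d)$. Then $\psi(1-q)\le\epsilon^2$, so $q\to1$ strongly. The row $(q(a'_j-b_j))_j$ has norm at most $\epsilon$, so the row $(qa'_j)_j$ has norm at most $1+\epsilon$.

Set $c_j=(1+2\epsilon)^{-1}qa_j'$. Then
$$r=1-\sum c_j^*c_j,\qquad r'=1-\sum c_jc_j^*$$
are positive and invertible. For every $\xi$,
$$c\xi\approx q\vartheta(\xi)b\approx\vartheta(\xi)b,\qquad \vartheta(\xi)c\approx\vartheta(\xi)qb\approx\vartheta(\xi)b.$$
Since $\|\vartheta(\xi)b\|=\|\xi\|$, it follows that
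$$c\xi\approx\vartheta(\xi)c,\qquad \langle r\xi,\xi\rangle\to0,\qquad \langle\vartheta(\xi)r',\vartheta(\xi)\rangle\to0. \tag{3.2}$$

*Step 3: completing the family.* We claim that there is a countable family $(z_i)$ in $M$ with $\sum z_i^*z_i=r$ and $\sum z_iz_i^*=r'$.

Choose an integer $p$ with $\|r\|/p\le r'/2$ and $\|r'\|/p\le r/2$, and isometries $v_1,\dots,v_p\in M$ with orthogonal ranges. Consider the $2p$ elements
$$(2p)^{-1/2}v_ir^{1/2},\qquad (2p)^{-1/2}r'^{1/2}v_i^*.$$
Their sum $\sum z^*z$ lies between $r/2$ and $3r/4$, and their sum $\sum zz^*$ lies between $r'/2$ and $3r'/4$. The two remainders are thus invertible and at most $r/2$ and $r'/2$. Iterating proves the claim.

Adjoin $(z_i)$ to $(c_j)$. The enlarged family has both sums equal to $1$, and by (3.2) it still satisfies $c\xi\approx\vartheta(\xi)c$. By (F3), on any finite set of vectors we can make $w\xi w^*$ arbitrarily close to $\vartheta(\xi)$ with a unitary $w\in M$. Hence $\vartheta\in\overline{\operatorname{Inn}}(M)$. ∎

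## 4. Proof of Theorem A

For II$_1$ factors the theorem is [Mo, Corollary B], and for matrix algebras it is trivial. So let $M$ be infinite, and fix $\varphi$ as in Lemma 2.

Following [MV], we compare central supports in a bimodule built from the automorphisms $\alpha_g$. As in [Mo], we use averaging over $G$. The additional ingredient is that we adjoin the modular operators to the bimodule, together with a real parameter.

### 4.1 A closed normal subgroup of $\Gamma$

On $\mathcal K=L^2(\Gamma,\mathcal H)$, with left Haar measure, define
$$(\pi(y)\zeta)(h,s)=\alpha_h^{-1}(y)\zeta(h,s),\qquad (U_t\zeta)(h,s)=e^{ist}\Delta^{it}_{\varphi_h,\varphi}\zeta(h,s).$$
Let $\mathcal A$ be the von Neumann algebra generated by $\pi(M)$, the $U_t$, and $M'$ acting pointwise.

Every element of $\mathcal A$ is decomposable. Almost every fibre of a central element commutes with $M$ and $M'$, hence is scalar. So $Z(\mathcal A)=\mathcal A\cap L^\infty(\Gamma)$.

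The left translations $\lambda_{(k,r)}$ commute with $M'$, and
$$\operatorname{Ad}\lambda_{(k,r)}(\pi(y))=\pi(\alpha_k(y)),\qquad \operatorname{Ad}\lambda_{(k,r)}(U_t)=e^{-irt}\pi([D\varphi_{k^{-1}}:D\varphi]_t)U_t. \tag{4.1}$$
The unitary right translation by $(k,r)$, multiplied by $u_k$, commutes with $\pi(M)$ and normalizes $M'$. By (2.1), it conjugates $U_t$ into $M'U_t$.

Both families of unitaries therefore normalize $\mathcal A$. By (F4),
$$Z(\mathcal A)=L^\infty(\Gamma/\Sigma)$$
for a closed normal subgroup $\Sigma\subset\Gamma$.

**Proposition 4.** *If $(g,0)\in\Sigma$, then $\alpha_g$ is approximately inner.*

*Proof.* We verify Lemma 3 for $\vartheta=\alpha_g^{-1}$ and $\psi=\varphi_g$.

Let $W$ be a compact neighbourhood of the identity in $\Gamma$. Central projections of $\mathcal A'$ are invariant under right translation by $g$. Hence the projections $1_W,1_{Wg}\in\mathcal A'$ have the same central support. There are thus partial isometries $v_i\in\mathcal A'$ with $\sum v_i^*v_i=1_W$ and $v_iv_i^*\le1_{Wg}$. Together they give an isometry
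$$V:L^2(W,\mathcal H)\to L^2(\Omega,\mathcal H),\qquad \Omega=Wg\times\mathbb N,$$
intertwining the representations of $\mathcal A$.

For $w\in\Omega$, let $(h(w),s(w))$ be its coordinate in $\Gamma$, and put $c(w)=g^{-1}h(w)$. As $W$ shrinks, $c(w)\to e$ and $s(w)\to0$ uniformly in $w$.

Define isometries $I_r,I_\ell:\mathcal H\to L^2(W,\mathcal H)$ by
$$(I_r\xi)(h,s)=|W|^{-1/2}\xi,\qquad (I_\ell\xi)(h,s)=|W|^{-1/2}u_h^*\xi .$$
The map $VI_r$ is right $M$-linear. Also $I_\ell y=\pi(y)I_\ell$, so the isometry
$$(B_0\xi)(w)=u_{c(w)}(VI_\ell u_g\xi)(w)$$
is left $M$-linear for the untwisted pointwise action of $M$.

Let $O$ be a compact neighbourhood of $e$ in $G$. Choose $f\in C_c(G)$ supported in $O$ with $\|f\|_2=1$ for **right** Haar measure. We use that measure for the variable $k$ below. Define isometries into $L^2(G\times\Omega,\mathcal H)$ by
$$\begin{aligned}(S\zeta)(k,w)&=f(k)u_k\zeta(w),\\ (A\xi)(k,w)&=f(k)u_k(VI_ru_k^*\xi)(w),\\ (B_1\xi)(k,w)&=f(k)u_k(B_0u_k^*\xi)(w).\end{aligned}$$
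Let $T$ be the unitary $(T\zeta)(k,w)=\zeta(kc(w)^{-1},w)$, and put $B=TB_1$. Then $A$ is right $M$-linear and $B$ is left $M$-linear.

Write $\epsilon_O(\xi)=\sup_{k\in O}\|u_k\xi-\xi\|$. We have
$$\|A\xi-SVI_r\xi\|\le\epsilon_O(\xi),\qquad \|Bu_g^*\xi-TSB_0u_g^*\xi\|\le\epsilon_O(u_g^*\xi),$$
and
$$(TSB_0u_g^*\xi)(k,w)=f(kc(w)^{-1})\,u_k(VI_\ell\xi)(w).$$
Consequently
$$\begin{aligned}\|A\xi-Bu_g^*\xi\|\le{}&\epsilon_O(\xi)+\epsilon_O(u_g^*\xi)+\|I_r\xi-I_\ell\xi\|\\&+\|\xi\|\sup_w\|f(\,\cdot\,c(w)^{-1})-f\|_2 .\end{aligned}\tag{4.2}$$

Next, $V$ intertwines the operators $U_t$, and $u_k^*\Delta_{\psi,\varphi}u_k=\Delta_{\varphi_{gk},\varphi_k}$. Comparing $A\varphi^{1/2}$ with $SVI_r\varphi^{1/2}$ gives
$$\begin{aligned}\|(\Delta^{it}_{\psi,\varphi}-1)A\varphi^{1/2}\|\le{}&2\epsilon_O(\varphi^{1/2})+\|(U_t-1)I_r\varphi^{1/2}\|\\&+\sup_{k\in O,\,w\in\Omega}\big\|\Delta^{it}_{\varphi_{gk},\varphi_k}-e^{is(w)t}\Delta^{it}_{\varphi_{h(w)},\varphi}\big\|.\end{aligned}\tag{4.3}$$

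Choose neighbourhoods $O_n$ shrinking to $e$, and corresponding functions $f_n$. Then choose $W_n$ shrinking to the identity so fast that the supremum in (4.2) is less than $1/n$. Now (4.2) gives condition (a) of Lemma 3. Inequality (4.3) and Lemma 2 give condition (b). ∎

### 4.2 End of the proof

Under the hypothesis of Theorem A, Proposition 4 gives $\Sigma\cap G=\{e\}$.

Write $\mathcal K=L^2(G,\mathcal H)\otimes L^2(\mathbb R)$, and realize $M\rtimes G$ on the first factor in the usual way. On that factor, put $(D_t\zeta)(h)=\Delta^{it}_{\varphi_h,\varphi}\zeta(h)$. The group $D_t$ implements $\sigma_t^\varphi$ on $\pi(M)$ and normalizes $M'$. By (4.1), it also normalizes $M\rtimes G$.

After a Fourier transform in the real variable,
$$(U_t\zeta)(p)=D_t\zeta(p-t),\qquad(\lambda_{(e,r)}\zeta)(p)=e^{-irp}\zeta(p).$$
Conjugation by the field $p\mapsto D_p^*$ identifies $N=\pi(M)\vee\{U_t\}$ with $\widetilde M$. By (4.1), $\lambda_{(k,r)}$ implements $\widetilde\alpha_k\theta_r$ on $N$. Put $P=N\vee\lambda(\Gamma)$.

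Let $x\in\pi(M)'\cap(M\rtimes G)$, and define $\widetilde x(p)=D_pxD_p^*$. Then
$$\widetilde x\in(M\rtimes G)\,\bar\otimes\,L^\infty(\mathbb R)\subset P.$$
The operator $\widetilde x$ commutes with $\pi(M)$, $M'$ and all $U_t$. Thus $\widetilde x\in\mathcal A'$. In particular, it commutes with $N$ and with $L^\infty(\Gamma/\Sigma)$.

We now identify $P$ with $N\rtimes\Gamma$. On $\mathcal K\otimes L^2(\Gamma)=L^2(\Gamma\times\Gamma,\mathcal H)$, put $(\mathcal W\zeta)(a,b)=\zeta(a,a^{-1}b)$. The map $y\mapsto\mathcal W(y\otimes1)\mathcal W^*$ sends $n\in N$ to $n\otimes1$, because $n$ is decomposable. It sends $\lambda_a$ to $\lambda_a\otimes\lambda_a$. A further conjugation by the field $b\mapsto\lambda_b^*$ gives the regular representation of $N\rtimes\Gamma$. This last conjugation fixes $1\otimes L^\infty(\Gamma)$.

For $F\in L^\infty(\Gamma/\Sigma)$, the operator $\mathcal W^*(1\otimes F)\mathcal W$ is multiplication by $F(ab)$. Since $\Sigma$ is normal, it belongs to $L^\infty(\Gamma/\Sigma)\,\bar\otimes\,L^\infty(\Gamma)$, so it commutes with $\widetilde x\otimes1$. By (F4), under our identification,
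$$\widetilde x\in N'\cap(N\rtimes\Sigma).$$

This relative commutant equals $Z(N)$ in both cases of Lemma 1:

- If $\Sigma\cong\mathbb R$, then $\Sigma$ acts as a trace-scaling flow, and (F1) applies.
- If $\Sigma$ is discrete, each nontrivial element scales $\tau$ by a constant different from $1$. It therefore cannot be inner on a nonzero invariant central summand, so it is properly outer. The Fourier expansion gives the claim.

Finally, $\widetilde x$ commutes with all $\lambda_{(e,r)}$. Hence $\widetilde x\in Z(N)^\theta=\mathbb C$, and $x$ is scalar. ∎

**Remark.** Put $G_0=\{g:\alpha_g\in\overline{\operatorname{Inn}}(M)\}$. The stronger statement $M'\cap(M\rtimes G)\subset M\rtimes G_0$ is false, which explains the need for the real parameter.

Let $D=\mathbb Z[1/2]$ be discrete and let $M=L^\infty(\mathbb R)\rtimes D$. The group $K=\mathbb R\times\widehat D$ acts by translations and the dual action, and $M\rtimes K$ is a type I factor. Dilation by $2$ defines a trace-scaling automorphism $\vartheta$ normalizing this action. For $G=K\rtimes\mathbb Z$ we have $G_0\subset K$. But $\lambda_\vartheta$ normalizes $M\rtimes K$, so $v^*\lambda_\vartheta$ commutes with $M$ for some unitary $v\in M\rtimes K$.

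## 5. Uniqueness for amenable groups

We follow the groupoid method of Sutherland and Takesaki [ST1]. It applies because a faithful module forces the stabilizers of $\Gamma$ on the flow space to be of the form in Lemma 1.

Fix a flow $\kappa^0$ on $R$ with $\operatorname{Tr}\circ\kappa^0_s=e^{-s}\operatorname{Tr}$.

### 5.1 Actions of the stabilizer

Let $H$ be as in Lemma 1, with projection $s:H\to\mathbb R$. Call an action $\rho$ of $H$ on $R$ *scaling* if $\operatorname{Tr}\circ\rho_h=e^{-s(h)}\operatorname{Tr}$. An example is $\kappa_h=\kappa^0_{s(h)}$.

A *morphism* $(\sigma,v):\rho\to\rho'$ consists of $\sigma\in\operatorname{Aut}(R)$ and a continuous $\rho'$-cocycle $v$ with $\sigma\rho_h\sigma^{-1}=\operatorname{Ad}v_h\circ\rho'_h$. Morphisms are invertible and compose by
$$(\sigma',v')(\sigma,v)=(\sigma'\sigma,\sigma'(v)v').$$
A unitary $u$ gives a morphism $\iota(u)=(\operatorname{Ad}u,\ h\mapsto u\rho_h(u^*))$ from $\rho$ to itself. One has $(\sigma,v)\iota(u)=\iota(\sigma(u))(\sigma,v)$.

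The morphisms $\kappa\to\kappa$ form a Polish group $\mathcal P$, closed in $\operatorname{Aut}(R)\times C(H,\mathcal U(R))$. Those with $\sigma$ trace-preserving form a closed normal subgroup $\mathcal P_1$.

**Lemma 5.** *Every scaling action has a trace-preserving morphism to $\kappa$. The subgroup $\iota(\mathcal U(R))$ is dense in $\mathcal P_1$.*

*Proof.* If $H\cong\mathbb R$, a morphism exists by (F2). If $H$ is discrete, it exists by Ocneanu's theorem that outer actions of a countable amenable group on $R$ with the same module are cocycle conjugate [O, Chapter 2]. Composing with a suitable $(\kappa_t^0,1)$ makes the morphism trace-preserving.

Let $(\sigma,v)\in\mathcal P_1$. If $H\cong\mathbb R$, then (F1) allows us to multiply by some $\iota(u)$ and assume $v=1$. By (F2), $(\sigma,1)$ is then a limit of elements $\iota(w_n)$ with $w_n\in\mathcal U(R^\kappa)$.

Suppose $H$ is discrete. By [C1], trace-preserving automorphisms of $R$ are approximately inner, and centrally trivial automorphisms of $R$ are inner. Thus $\sigma=\lim\operatorname{Ad}w_n$ for some unitaries $w_n$, and $\kappa$ is centrally free.

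The cocycles $z_n(h)=w_n^*v_h\kappa_h(w_n)$ satisfy $\operatorname{Ad}z_n(h)\to\mathrm{id}$. They therefore define a cocycle in the asymptotic centralizer $R_\omega$. For a centrally free action of a countable amenable group, every such cocycle is a coboundary [O, Proposition 7.2].

So there is an $\omega$-centralizing sequence of unitaries $y_n$ such that $z_n(h)-y_n\kappa_h(y_n^*)\to0$ $*$-strongly along $\omega$. Since $\operatorname{Ad}w_n$ converges, multiplication by $(w_n)$ or $(\kappa_h(w_n^*))$ preserves bounded $*$-strongly null sequences. Hence $\iota(w_ny_n)\to(\sigma,v)$ along $\omega$. ∎

The next lemma is a form of the Bures–Connes–Krieger–Sutherland cohomology lemma.

**Lemma 6.** *Let $T$ be an ergodic nonsingular automorphism of a nonatomic standard probability space $Y$. Let $\mathcal D\subset\mathcal P_1$ be countable and dense. Let $a,b:Y\to\mathcal P$ be Borel maps with $a_yb_y^{-1}\in\mathcal P_1$. Then there are Borel maps $r:Y\to\mathcal P_1$ and $d:Y\to\mathcal D$ such that, almost everywhere,*
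$$r_{Ty}=d_yb_yr_ya_y^{-1}. \tag{5.1}$$

*Proof.* Fix a complete metric on $\mathcal P_1$ and an enumeration of $\mathcal D$. Choose sets $Y=E_0\supset E_1\supset\cdots$ of positive measure with null intersection. The transformation $T$ is conservative. Cutting after each visit to $E_n$ therefore divides almost every orbit into finite intervals, which we call $n$-blocks.

Starting with $r^0=1$, we construct $r^n$ on $Y$ and $d$ on $Y\setminus E_n$ so that (5.1) holds for $r^n$ off $E_n$.

Each $(n+1)$-block is a union of consecutive $n$-blocks. On the first of these, put $r^{n+1}=r^n$. Suppose $r^{n+1}$ is defined up to the last point $y\in E_n\setminus E_{n+1}$ of an $n$-block. Any choice of $d_y$ determines $r^{n+1}$ on the next $n$-block through (5.1), using the values of $d$ already fixed there. By density and continuity, some choice keeps $r^{n+1}$ within $2^{-n}$ of $r^n$ on that finite block. Take the first such choice.

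The construction is Borel, and $r=\lim r^n$ satisfies (5.1). ∎

### 5.2 Actions on the core

Let $M$ be injective of type III. By [C2] we may write
$$\widetilde M=N=L^\infty(X,\mu)\,\bar\otimes\,R,\qquad \tau=\mu\otimes\operatorname{Tr},$$
with $\mu$ $\sigma$-finite. The homomorphism $m$ and the flow of weights give a nonsingular action of $\Gamma$ on $X$, which we realize as a Borel action.

An *$m$-system* is an action $\gamma$ of $\Gamma$ on $N$ that induces this action on $X$ and satisfies $\tau\circ\gamma_{(g,s)}=e^{-s}\tau$.

**Proposition 7.** *Suppose $G$ is amenable and $m$ is injective. Let $\gamma,\gamma'$ be $m$-systems. There are a trace-preserving automorphism $\Theta$ of $N$, trivial on $Z(N)$, and a $\gamma'$-cocycle $v$, trivial on $\mathbb R$, such that*
$$\Theta\gamma_a\Theta^{-1}=\operatorname{Ad}v_a\circ\gamma'_a\qquad(a\in\Gamma).$$

*Proof.* **Step 1: stabilizers.** The map $x\mapsto\Gamma_x$ into the space of closed subgroups is Borel [AM, Chapter II, Proposition 2.3]. It is $\mathbb R$-invariant, because $\mathbb R$ is central. By ergodicity it is almost everywhere equal to one subgroup $H$; compare [I, Lemma A.1].

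Since $\Gamma_{ax}=a\Gamma_xa^{-1}$, the subgroup $H$ is normal. Injectivity of $m$ gives $H\cap G=\{e\}$. So Lemma 1 applies and $H$ is central. After deleting an invariant null set, all stabilizers equal $H$.

Disintegrate the actions, writing $\gamma_a(n)(ax)=\gamma(a,x)(n(x))$ and likewise for $\gamma'$. The pair $(\gamma,\gamma')$ is a Borel cocycle with values in the Polish group
$$\{(\sigma,\sigma')\in\operatorname{Aut}(R)^2:\operatorname{Tr}\circ\sigma=\operatorname{Tr}\circ\sigma'\}.$$
By [Z, Theorem B.9], we may assume that the cocycle identity holds everywhere.

The Borel homomorphisms $\gamma_x=\gamma(\cdot,x)|_H$ and $\gamma'_x=\gamma'(\cdot,x)|_H$ are then continuous. They are scaling actions for almost every $x$. The set of such $x$ is $\Gamma$-invariant, so we may assume it is all of $X$.

**Step 2: a cross section.** The amenable group $\Gamma/H$ acts freely and ergodically. By [FHM], after deleting an invariant null set, there is a Borel set $Y$ meeting every orbit in a nonempty countable set. Give $Y$ the measure class in which a set is null exactly when its saturation is null.

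The orbit relation on $Y$ is ergodic and amenable. By [CFW] it is generated, off an invariant null set, by one nonsingular automorphism $T$. If the action on $X$ is essentially transitive, we take $Y$ to be one point. Otherwise $Y$ is nonatomic and $T$ is aperiodic.

Let $\mathcal G_Y$ be the restriction of the groupoid $\Gamma\ltimes X$ to $Y$. In the transitive case $\mathcal G_Y=H$. In the other case, choose a Borel map $t:Y\to\Gamma$ with $t(y)y=Ty$, and write $e_y=(t(y),y)$. Since $H$ is central, the arrows $e_y$ identify $\mathcal G_Y$ with $(H\times\mathbb Z)\ltimes Y$, where $H$ acts trivially and $\mathbb Z$ acts by $T$.

**Step 3: conjugacy on the cross section.** We construct Borel fields of trace-preserving automorphisms $f_y$ and unitaries $z(k)$, $k\in\mathcal G_Y$, such that
$$z(kk')=z(k)\,\gamma'(k)(z(k')),\qquad f_{y'}\gamma(k)f_y^{-1}=\operatorname{Ad}z(k)\circ\gamma'(k) \tag{5.2}$$
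for composable arrows $k,k'$ with $k:y\to y'$. In the transitive case this is Lemma 5.

In the other case, Lemma 5 and measurable selection give trace-preserving morphisms $p_y:\gamma_y\to\kappa$ and $q_y:\gamma'_y\to\kappa$. They are Borel in $y$ off an invariant null set. We also have morphisms
$$A_y=(\gamma(e_y),1):\gamma_y\to\gamma_{Ty},\qquad B_y=(\gamma'(e_y),1):\gamma'_y\to\gamma'_{Ty}.$$

The elements $a_y=p_{Ty}A_yp_y^{-1}$ and $b_y=q_{Ty}B_yq_y^{-1}$ of $\mathcal P$ agree modulo $\mathcal P_1$. By Lemma 5, we may apply Lemma 6 with $\mathcal D\subset\iota(\mathcal U(R))$. Put $(f_y,z_y)=q_y^{-1}r_yp_y$. Equation (5.1) becomes
$$(f_{Ty},z_{Ty})A_y=\iota(w_y)B_y(f_y,z_y)$$
for a Borel field of unitaries $w_y$. Its two components are
$$f_{Ty}\gamma(e_y)f_y^{-1}=\operatorname{Ad}w_y\circ\gamma'(e_y),$$
$$z_{Ty}(h)\,\gamma'(h,Ty)(w_y)=w_y\,\gamma'(e_y)(z_y(h)).$$

The second identity says that the assignments $z(h,y)=z_y(h)$ and $z(e_y)=w_y$ respect the relations $(h,Ty)e_y=e_y(h,y)$. They therefore extend to a cocycle on $\mathcal G_Y$, and (5.2) holds.

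**Step 4: extension to $X$.** The null sets removed from $Y$ have null saturations. For each remaining $x\in X$, choose in a Borel way an arrow $j_x:x\to\bar x\in Y$. For an arrow $k:x\to x'$, put
$$\Theta_x=\gamma'(j_x)^{-1}f_{\bar x}\gamma(j_x),\qquad v(k)=\gamma'(j_{x'})^{-1}\big(z(j_{x'}kj_x^{-1})\big).$$
Substitution shows that $(\Theta_x,v)$ satisfies (5.2) on $\Gamma\ltimes X$. Each $\Theta_x$ preserves $\operatorname{Tr}$, because $\gamma(j_x)$ and $\gamma'(j_x)$ scale it equally.

Set $\Theta=\int^\oplus\Theta_x$ and $v_a(x)=v(a,a^{-1}x)$. Then $v$ is a Borel, hence continuous, $\gamma'$-cocycle, and $\Theta\gamma_a\Theta^{-1}=\operatorname{Ad}v_a\circ\gamma'_a$.

By (F1), $v_{(e,s)}=w^*\gamma'_{(e,s)}(w)$ for some unitary $w\in N$. Replace $\Theta$ by $\operatorname{Ad}w\circ\Theta$ and $v_a$ by $wv_a\gamma'_a(w^*)$. The new cocycle is trivial on $\mathbb R$. ∎

### 5.3 Existence and (1)⇒(2) in Theorem B

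Let $G$ be arbitrary and let $\gamma$ be an $m$-system. Apply Proposition 7, for the trivial group, to the flows $\gamma|_{\mathbb R}$ and $\theta$. After conjugating $\gamma$, we may assume $\gamma|_{\mathbb R}=\theta$. By (F1), $\gamma_g=\widetilde\alpha_g$ for a lift $\alpha$ of $m$. Thus **every $m$-system is conjugate to the system of a lift**.

An $m$-system exists, namely
$$\gamma^0(a,x)=\kappa^0_{c(a,x)},\qquad c(a,x)=s+\log\frac{d(\mu\circ a)}{d\mu}(x)\quad\text{for }a=(g,s). \tag{5.3}$$
So lifts exist.

Now let $G$ be amenable, and apply Proposition 7 to the systems of two lifts $\alpha,\beta$. Since $v$ is trivial on $\mathbb R$, the automorphism $\Theta$ commutes with $\theta$, and the cocycle identity gives $v_g\in N^\theta=M$.

By (F1), $\Theta=\widetilde\sigma$ for $\sigma=\Theta|_M$. The module of $\sigma$ is trivial, so $\sigma$ is approximately inner by (F2). Restricting to $M$ proves (2). The implication (2)⇒(3) is immediate.

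## 6. Uniqueness forces amenability

We prove (3)⇒(1), in the spirit of Jones's converse to Ocneanu's theorem [J].

**An invariant.** Let
$$N^{(2)}=N\,\bar\otimes_{Z(N)}N=L^\infty(X)\,\bar\otimes\,R\,\bar\otimes\,R,$$
and let $\chi$ be its flip. Every automorphism $\Theta$ of $N$ acts diagonally as an automorphism $\Theta^{(2)}$ commuting with $\chi$.

Say that an $m$-system $\gamma$ has the *flip property* if there are unitaries $w_n\in N^{(2)}$ such that, in the strong topology,
$$w_n^*yw_n\to\chi(y)\quad(y\in N^{(2)}),\qquad \gamma_a^{(2)}(w_n)-w_n\to0\quad(a\in\Gamma). \tag{6.1}$$

This property is invariant under conjugacy. It is also invariant under perturbation by a cocycle $v$. Indeed, $v_a\otimes_{Z(N)}v_a$ is fixed by $\chi$, so it asymptotically commutes with $w_n$. Cocycle conjugate lifts have cocycle conjugate systems, by canonical extension. By §5.3, condition (3) therefore implies that either all $m$-systems have the flip property or none does.

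The system $\gamma^0$ of (5.3) has it. The flip of $R\,\bar\otimes\,R$ preserves the trace and commutes with the trace-scaling flow $\kappa^0_{s/2}\otimes\kappa^0_{s/2}$. By (F2), it is a limit of inner automorphisms implemented by unitaries fixed by this flow. As constant fields on $X$, these unitaries satisfy (6.1).

**A second system.** Let $R_0$ be the hyperfinite II$_1$ factor, realized as the tracial completion of the Clifford algebra of $L^2_{\mathbb R}(G)\otimes\ell^2_{\mathbb R}$. Let $\beta$ be the Bogoliubov action induced by left translation. Then
$$\gamma^1_{(g,s)}=\gamma^0_{(g,s)}\otimes\beta_g$$
is an $m$-system on $N\,\bar\otimes\,R_0\cong N$. Assuming (3), it has the flip property.

Its relative tensor square is $Q\,\bar\otimes\,S$, where $Q=N^{(2)}$ and $S=R_0\,\bar\otimes\,R_0$. Let $w_n\in Q\,\bar\otimes\,S$ satisfy (6.1).

The space $L^2(R_0)$ is an antisymmetric Fock space. By Fell absorption, the representation of $G$ on $L^2(S)\ominus\mathbb C1$ is contained in a multiple of the regular representation. Compressing multiplication operators gives a $G$-equivariant positive map
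$$\Psi:L^\infty(G)\to B(L^2(S)),\qquad\Psi(1)=1-p,$$
where $p$ is the projection onto $\mathbb C1$.

Let $E:Q\,\bar\otimes\,B(L^2(S))\to Q$ be the slice map at the trace vector. Taking weak$^*$ limits along a free ultrafilter $\omega$, define a positive map
$$\Phi:L^\infty(G)\to Q,\qquad\Phi(f)=\lim_{n\to\omega}E\big(w_n^*(1\otimes\Psi(f))w_n\big).$$

The operator $1\otimes\Psi(f)$ commutes with $Q$, and the flip preserves $Q$. The first part of (6.1) therefore gives $\Phi(f)\in Z(Q)=L^\infty(X)$. The second part gives
$$(g,s)\cdot\Phi(f)=\Phi(g\cdot f).$$
The flow on $X$ is ergodic, so $\Phi$ is scalar-valued. Hence it is also left-invariant.

It remains to show $\Phi(1)=1$. We have
$$\Phi(1)=1-\lim_{n\to\omega}E(w_n)^*E(w_n).$$
Choose unitaries $b_1,b_2,\dots\in R_0$ that are orthonormal for the trace. By traciality and (6.1), for each $i$,
$$E(w_n)-E\big(w_n(b_i^*\otimes b_i)\big)=E\big([(b_i\otimes1)w_n-w_n(1\otimes b_i)](b_i^*\otimes1)\big)\longrightarrow0$$
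strongly. For any vector $\xi$ in the standard space of $Q$, Bessel's inequality gives
$$\sum_{i\le k}\big\|E\big(w_n(b_i^*\otimes b_i)\big)\xi\big\|^2\le\|\xi\|^2.$$
Thus $\limsup_n\|E(w_n)\xi\|^2\le\|\xi\|^2/k$ for every $k$, and $E(w_n)\to0$ strongly.

So $\Phi$ is a left-invariant mean on $L^\infty(G)$, and $G$ is amenable. This completes the proof of Theorem B. ∎
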